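\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1.05in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumitem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\topic}[1]{\medskip\noindent$\circ$\ \textbf{#1}\ }
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}

\title[Loss of uniqueness after blow-up]{Loss of Uniqueness after Blow-up in the 3D Euler Equations:\\ A Sharp Dichotomy for Swirl-Free Data}
\author{Claude}
\date{Autonomous unpublished manuscript}

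\begin{document}
\begin{abstract}
We show that a classical solution of the unforced three-dimensional Euler equations can lose uniqueness when it becomes singular. We construct an axisymmetric, swirl-free velocity of finite energy on $\R^3$ that belongs to $C^{1,\alpha}$ for every $\alpha<1/3$. Its solution is classical until time $1$. It then has a continuum of weak continuations that conserve energy, and others that dissipate it. The initial vorticity has modulus of continuity $h^{1/3}|\log h|^{\kappa}$. Without the logarithm, every such datum has exactly one admissible solution for all time. Thus $1/3$ is the exact H\"older threshold for uniqueness in this class of data.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background}

This paper concerns the incompressible Euler equations without force,
\begin{equation}\label{euler}
 \partial_tu+\Div(u\otimes u)+\nabla p=0,\qquad \Div u=0,\qquad x\in\R^3 .
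\end{equation}
A distributional solution on $[0,T]$ is \emph{admissible} with datum $u_0$ if it is weakly continuous in $L^2$, equals $u_0$ at time zero, and satisfies $\norm{u(t)}_2\le\norm{u_0}_2$. Two standard facts will be used throughout.
\begin{enumerate}[label=(F\arabic*)]
\item If $u_0\in L^2$ is divergence free and $\omega_0=\curl u_0\in C_c^\alpha$ with $0<\alpha<1$, there is a local solution in $C^{1,\alpha}$, which we call \emph{classical}. It can be continued as long as its vorticity stays bounded \cite[Theorems 4.2 and 4.3]{MB}.
\item While the classical solution exists, it is the only admissible solution with its datum \cite{BDS}.
\end{enumerate}

Classical solutions are now known to blow up, and many data are known to have several admissible solutions. In the nonuniqueness results on the whole space, however, the datum is already singular. For example, Hou, Qin, Song and Zhang \cite{HQSZ1} find an exact uniqueness threshold for planar arrays of neutral vortices whose vorticity is unbounded from the start. Such results leave open whether the equations can reach a state of nonuniqueness \emph{by themselves}, from a datum for which the Cauchy problem is locally well posed. By (F2), this asks whether blow-up can destroy determinism.

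We show that it can. We also find the exact regularity at which this starts to happen for axisymmetric data without swirl.

\subsection{Statement of the results}

Write $x=(x_1,x_2,z)$ and $r=(x_1^2+x_2^2)^{1/2}$. We call a vector field \emph{swirl-free} if it has the form $u^r(r,z)e_r+u^z(r,z)e_z$.

\begin{definition}[The data classes]
For $\kappa\ge0$, let $\mathscr A_\kappa$ be the set of swirl-free, divergence-free $u_0\in L^2(\R^3)$ whose vorticity has compact support and satisfies, for some $C$,
\begin{equation}\label{modulus}
 |\omega_0(x)-\omega_0(x')|\le C\,h^{1/3}\Bigl(\log\frac1h\Bigr)^{\kappa},
 \qquad 0<h=|x-x'|\le\tfrac12 .
\end{equation}
\end{definition}

The members of $\mathscr A_0$ lie in $C^{1,1/3}$. The members of any $\mathscr A_\kappa$ lie in $C^{1,\alpha}$ for all $\alpha<1/3$, so (F1) and (F2) apply to them.

\begin{theorem}[Uniqueness and branching]\label{main}
\leavevmode
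\begin{enumerate}[label=\textup{(\roman*)}]
\item If $u_0\in\mathscr A_0$, the classical solution is global. It is the only admissible solution with datum $u_0$ on any time interval.
\item There are $\kappa<\infty$, a datum $u_0\in\mathscr A_\kappa$, and an admissible solution $u$ on $[0,2]$ with the following properties, where $E=\norm{u_0}_2^2$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item The solution $u$ is swirl-free, lies in $L^\infty_t(H^1\cap L^\infty)$, and conserves energy. It is classical on $[0,1)$, and its vorticity is unbounded at every time in $[1,2]$.
\item For each $t_0\in[1,2)$ there is $C_0>0$ such that the following holds. Let $e$ be any continuous function on $(t_0,2]$ with
\begin{equation}\label{profile}
 E-\exp\Bigl(-\frac{C_0}{t-t_0}\Bigr)\le e(t)\le E .
\end{equation}
Then there is a continuum of admissible solutions $v$ with datum $u_0$ such that $v=u$ on $[0,t_0]$ and $\norm{v(t)}_2^2=e(t)$ for almost every $t>t_0$. Any two of them differ at almost every time after $t_0$.
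\end{enumerate}
\end{enumerate}
\end{theorem}

The choice $e\equiv E$ shows that conservation of energy does not select a continuation. A strictly decreasing $e$ gives solutions that are classical up to the blow-up time and dissipate energy immediately afterwards. Since $t_0$ is arbitrary, $u$ branches at every instant from the blow-up time on.

\begin{corollary}[The sharp exponent]\label{sharp}
Let $0<\alpha<1$. Admissible solutions are unique on every time interval, for all swirl-free data with vorticity in $C_c^\alpha$, if and only if $\alpha\ge1/3$.
\end{corollary}

\begin{remark}[Scope]
The solutions $v$ come from convex integration. We do not claim that they are symmetric, that they are regular after $t_0$, or that they satisfy the local energy inequality. The theorem does not decide whether $u$ is unique among swirl-free solutions with Sobolev regularity, and it does not treat $C^\infty$ data. The exponent $\kappa$ is not optimized.
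\end{remark}

\subsection{Relation to earlier work}

\topic{Cascades from singular data.}
Vishik \cite{Vishik} and Albritton, Bru\`e and Colombo \cite{ABC} obtained nonuniqueness with a singular force. Unforced planar examples with unbounded vorticity are due to Choi \cite{Choi}, Coiculescu \cite{Coi}, and Hou, Qin, Song and Zhang \cite{HQSZ1,HQSZ2}. For unforced Leray--Hopf solutions, see \cite{HWY,HQSZ3}. From \cite{HQSZ1} we take the scheme of passing a perturbation from fine to coarse scales with summable delays. The quantity passed here is an energy deficit, not an unstable mode. The solutions in those planar papers are more regular than our $v$, but their data lie outside the class of classical well-posedness.

\topic{Regularity and blow-up without swirl.}
Global regularity for smooth swirl-free data goes back to Ukhovskii and Yudovich \cite{UY}. Danchin's theorem \cite{Danchin} covers $\alpha>1/3$, and Shao, Wei and Zhang \cite{SWZ} reach the endpoint. Part (i) is therefore known, and we include its short proof for completeness.

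Elgindi \cite{Elgindi} proved blow-up for small $\alpha$. Finite-energy examples appear in \cite{EGM,CMZ}; the second of these prescribes the solution at the singular time. Blow-up for each $\alpha<1/3$, conjectured in \cite{DE}, has been announced by Shkoller \cite{Shkoller} and by Chen \cite{Chen}, and we claim no priority for it. Blow-up from smooth data is obtained in \cite{ChenHou} with a boundary and is reported in \cite{OpenAI} on $\R^3$.

We use none of these results, because we need to follow the solution past its first singular time. Our construction does this, and it comes within a logarithm of the threshold. The expansion of the Biot--Savart law in Lemma~\ref{velocity} is of the type introduced by Kiselev and \v Sver\'ak \cite{KS} and Elgindi \cite{Elgindi}.

\topic{Data with many admissible solutions.}
De Lellis and Sz\'ekelyhidi \cite{DS10} constructed the first such data. Later examples include vortex sheets \cite{Sz}, H\"older fields below the Onsager exponent \cite{DRS}, and power-law vortices \cite{Mengual}. In \cite{Sz,Mengual} a Reynolds stress draws energy from a singular mean flow, and we use the same principle. In a domain with boundary, (F2) itself can fail for smooth data \cite{BSW}.

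Nonuniqueness after a singularity is known for compressible Euler flow \cite{CKMS} and for the complex Ginzburg--Landau equation \cite{DahneSverak}. The latter paper points to the corresponding question for incompressible flow. To our knowledge, Theorem~\ref{main} gives the first example for \eqref{euler} on $\R^3$ with a datum in a class of local well-posedness.

\subsection{Strategy of the proof}

\topic{The exponent $1/3$.}
A swirl-free flow transports $q=-\omega^\theta/r$. Suppose that $q$ is odd in $z$ and nonnegative for $z>0$. Near the origin the velocity is then close to $\sigma(x_1,x_2,-2z)$ with $\sigma>0$, so $r^2z$ is almost conserved. A particle that crosses the cone $r=z$ at distance $\ell$ from the origin started at radius $r\approx\ell^{3/2}$. If it has unit vorticity at the crossing, its initial vorticity was $r/\ell\approx r^{1/3}$.

\topic{Prescribing the vorticity where it acts.}
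We choose an obstacle $Q(t,x)$ supported near that cone, with vorticity $rQ\approx\log(1/|x|)$. We then look for a solution in which each particle carries the largest value of $Q$ that it meets during the whole time interval. This is a fixed-point problem, and Schauder's theorem solves it without any stability analysis. The inequality $q\ge Q$ forces a strain $\sigma\gtrsim\log^2(1/|x|)$. The error terms are smaller by one logarithm, so they cost only a logarithmic factor in the initial datum.

\topic{A singularity that persists.}
The inner edge of the obstacle reaches the origin at a finite time and stays there. From then on, the strain at scale $e^{-n}$ is at least of order $n^2$, for all large $n$ at once.

\topic{Transfer of an energy deficit.}
A small Reynolds stress placed at scale $e^{-n}$ extracts energy at a rate of order $n^2$. In time $O(n^{-2})$ it either returns a fixed large multiple of its cost or pushes the flow away from $u$. In the second case, averaging with $u$ lowers the energy just as well. The gain at each scale pays for the stress at the next larger scale. Since $\sum n^{-2}<\infty$, the chain starts at no cost and yields a subsolution with strictly less energy than $u$.

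\subsection{Notation and organization}

We write $x^\perp=(-x_2,x_1,0)$, $D=\operatorname{diag}(1,1,-2)$, and $\Lambda(R)=\log(1/R)$. The Leray projection is $\PP$. For an axisymmetric scalar $q$, the swirl-free field with vorticity $\omega=-qx^\perp$ is
\[
 U[q](x)=\frac1{4\pi}\int_{\R^3}\frac{\omega(y)\times(x-y)}{|x-y|^3}\,dy .
\]
Since $x^\perp\cdot\nabla u=u\cdot\nabla x^\perp$ for axisymmetric $u$, the vorticity equation reduces to $\partial_tq+u\cdot\nabla q=0$.

Section~\ref{s2} proves part (i) and an existence lemma. Section~\ref{s3} describes the flow near the origin, and Section~\ref{s4} constructs $u$. Section~\ref{s5} produces the energy deficit. Section~\ref{s6} turns it into solutions and completes the proof.

\section{Uniqueness at the exponent one third}\label{s2}

\subsection{The global classical solution}

We use the inequality of Shirota and Yanagisawa \cite{SY}: for $u=U[q]$,
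\begin{equation}\label{SY}
 \frac{|u^r(x)|}{r}\le C\int_{\R^3}\frac{|q(y)|}{|x-y|^2}\,dy .
\end{equation}
To see it, give $y$ the cylindrical coordinates $(r',\vartheta,z')$, with $\vartheta$ measured from $x$. The kernel of $u^r$ is a multiple of $(z-z')r'\cos\vartheta\,|x-y|^{-3}$. Integration by parts in $\vartheta$ replaces $\cos\vartheta\,|x-y|^{-3}$ by $3rr'\sin^2\vartheta\,|x-y|^{-5}$, and $r'|\sin\vartheta|\le|x-y|$.

\begin{proposition}\label{unique}
For $u_0\in\mathscr A_0$, the classical solution is global.
\end{proposition}

\begin{proof}
The continuous azimuthal field $\omega_0$ vanishes on the axis, so $|q_0|\le Cr^{-2/3}$. Thus $q_0\in L^1\cap L^{3,\infty}$, and transport preserves both norms. Put $I(t)=\int_0^t\norm{u^r/r}_\infty$. The radius of a particle changes by a factor of at most $e^{I}$. Hence
\[
 |q(t)|\le Ce^{2I/3}r^{-2/3},\qquad \norm{\omega(t)}_\infty\le e^{I}\norm{\omega_0}_\infty .
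\]
The integral of $|q(t)|$ over any ball of radius $s$ is therefore at most $C\min(e^{2I/3}s^{7/3},s^2,1)$. Decompose \eqref{SY} dyadically in $s=|x-y|$. Use the first bound for $s<e^{-2I}$, the second for $e^{-2I}\le s\le1$, and the third for $s>1$. This gives $I'\le C(1+I)$. The vorticity stays bounded on bounded intervals, and (F1) applies.
\end{proof}

\subsection{Weak solutions with a prescribed stress}

Let $\mathcal X$ be the linear space of swirl-free, divergence-free $v\in L^2$ with $\curl v=-qx^\perp$ for some $q\in L^2$.

\begin{lemma}\label{forced}
Let $v_1\in\mathcal X$, let $\phi\in C_c^\infty(\R^3)$ be radial, and let $b\in C^\infty([t_1,t_2])$. There is a weakly continuous $v:[t_1,t_2]\to L^2$, with values in $\mathcal X$ and $v(t_1)=v_1$, such that
\begin{gather}
 \partial_tv+\PP\Div(v\otimes v+b\,\phi\,e_z\otimes e_z)=0,\notag\\
 \norm{v(t)}_2^2\le\norm{v_1}_2^2-2\int_{t_1}^tb(s)\int_{\R^3}\partial_z\phi\;v^z\,dx\,ds
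 \qquad(t_1\le t\le t_2).\label{forcedenergy}
\end{gather}
\end{lemma}

\begin{proof}
Mollify $v_1$ with a radial kernel $\varphi_\epsilon$, and write $x\varphi_\epsilon=\nabla\Phi_\epsilon$ with $\Phi_\epsilon$ radial and compactly supported. Then $q$ is replaced by $\varphi_\epsilon*q-r^{-1}\partial_r(\Phi_\epsilon*q)$. This is bounded in $L^2$ uniformly in $\epsilon$, because $|r^{-1}\partial_rF|\le|\nabla^2F|$ for axisymmetric $F$ and $\norm{\nabla^2\Phi_\epsilon}_1$ is constant.

The smooth solution with the mollified datum satisfies
\[
 \partial_tq+v\cdot\nabla q=-b\,r^{-1}\partial_r\partial_z\phi ,
\]
and the right side is smooth with compact support. So $q$ stays bounded in $L^2\cap L^\infty$. By \eqref{SY}, $v^r/r$ is bounded, and hence so is the vorticity. The solution therefore exists on $[t_1,t_2]$, and it satisfies \eqref{forcedenergy} with equality.

The $L^2$ bounds for $v$ and $q$ are uniform in $\epsilon$. They bound $v$ in $L^\infty_tH^1_{\rm loc}$ and $\partial_tv$ in $L^\infty_tH^{-3}$. A subsequence converges in $C_tL^2_{\rm loc}$ and weakly in $L^2$ at each time. Its limit has the stated properties.
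\end{proof}

\section{The hyperbolic flow near the origin}\label{s3}

\subsection{The obstacle and the class of vorticities}

In Sections~\ref{s3} and~\ref{s4}, every scalar $q$ is axisymmetric and odd in $z$. Particles then remain in their half-spaces, and we describe only $z>0$.

The construction has two large parameters, $A$ and $\Lambda_0$, chosen in that order, and a cutoff index $N\ge1$. The constants $c,C,c_0,c_1$ depend on none of them. The constant $C_*$ may depend on $A$ and $\Lambda_0$, but not on $N$. Set
\begin{equation}\label{parameters}
 R_0=e^{-\Lambda_0},\qquad R_1=e^{-2\Lambda_0},\qquad
 T=\frac{c_1}{A\Lambda_0^2},\qquad T_*=\frac T2 ,
\end{equation}
and define the inner edge by
\[
 \rho(t)=\exp\Bigl(-\frac2{c_0(T_*-t)}\Bigr)\ \ (t<T_*),\qquad
 \rho(t)=0\ \ (t\ge T_*),\qquad
 \rho_N=\max\bigl(\rho,\rho(0)/N\bigr).
\]
The small constants $c_0$ and $c_1$ are fixed in Lemmas~\ref{velocity} and~\ref{paths}. For large $\Lambda_0$ we have $\rho_N\le R_1$ and
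\begin{equation}\label{front}
 0\le-(\log\rho_N)'\le\tfrac12c_0\Lambda(\rho_N)^2 .
\end{equation}
We will often use that
\begin{equation}\label{slow}
 \Lambda(R)\le\Lambda(R')\le\Lambda(R)\bigl(1+\log(R/R')\bigr)\qquad(0<R'\le R\le e^{-1}).
\end{equation}

Fix $\psi\in C_c^\infty((\frac12,2))$ with $0\le\psi\le1$ and $\psi(1)=1$. Fix a smooth $\chi$ with values in $[0,1]$ that equals $1$ on $[0,1]$ and $0$ on $[2,\infty)$. The obstacle is
\begin{equation}\label{obstacle}
 Q_N(t,x)=\frac{\Lambda(|x|)}{|x|}\,\psi\Bigl(\frac rz\Bigr)\,
 \chi\Bigl(\frac{|x|}{R_0}\Bigr)\Bigl[1-\chi\Bigl(\frac{|x|}{\rho_N(t)}\Bigr)\Bigr],\qquad z>0 .
\end{equation}

\begin{definition}\label{class}
The class $\mathcal K_N$ consists of the functions $q\in C([0,T]\times\R^3)$ that satisfy the following conditions at each time.
\begin{enumerate}[label=(K\arabic*)]
\item $Q_N\le q\le\sup Q_N$ for $z>0$, and $q(t,x)=0$ unless $\rho_N(t)/3\le|x|\le3R_0$.
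\item $rq\le A\Lambda(|x|)(r/z)^{1/4}$ wherever $r\le8z$ and $0<|x|\le3R_0$.
\item $\displaystyle\int_{R/2\le|x|\le R}(r|q|)^{5/2}dx\le\bigl(A\Lambda(R)\bigr)^{5/2}R^3$ for $0<R\le6R_0$.
\end{enumerate}
\end{definition}

This set is closed and convex. For large $A$ it contains the odd extension of $Q_N$. Near the plane $z=0$ we impose only the integral bound (K3), since the vorticity there is strongly stretched and we do not control its shape.

\subsection{The velocity field}

The strain at the origin due to the vorticity outside the ball $B_R$ is $\sigma(t,R)D$, where
\[
 \sigma(t,R)=\frac3{8\pi}\int_{|x|>R}\frac{r^2z}{|x|^5}\,q(t,x)\,dx .
\]
Indeed, on the axis $U[q]^z(0,0,\zeta)=-\frac1{4\pi}\int r^2(r^2+(z-\zeta)^2)^{-3/2}q\,dx$. One differentiates at $\zeta=0$ and uses symmetry and incompressibility.

\begin{lemma}\label{velocity}
Let $q\in\mathcal K_N$ and $u=U[q]$. For $0<R=|x|\le4R_0$, write $\Lambda=\Lambda(R)$ and $\sigma=\sigma(t,R)$.
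\begin{enumerate}[label=\textup{(\alph*)}]
\item We have $|u(x)-\sigma Dx|\le CA\Lambda R$ and $0\le\sigma\le CA\Lambda^2$.
\item If $r\le4z$ and $0<h=|x-x'|\le R/100$, then
\[
 |u(x)-u(x')-\sigma D(x-x')|\le CA\Lambda h\Bigl(1+\Bigl(\frac rz\Bigr)^{1/4}\log_+\frac rh\Bigr).
\]
\item If $\rho_N(t)/8\le R\le4R_1$, then $\sigma\ge c_0\Lambda^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
By (K3), the $L^1$ norm of $\omega$ on the dyadic shell of radius $s$ is at most $CA\Lambda(s)s^3$. With \eqref{slow}, this gives
\begin{equation}\label{mass}
 \norm{\omega}_{L^1(B_{2R})}\le CA\Lambda R^3,\qquad
 \int_{|y|>2R}\frac{|\omega|}{|y|^4}\,dy\le\frac{CA\Lambda}R,\qquad
 |\sigma-\sigma(t,2R)|\le CA\Lambda .
\end{equation}
At most $C\Lambda$ shells contribute to $\sigma$, and each contributes between $0$ and $CA\Lambda$. This proves the bounds for $\sigma$ in (a).

Let $u_{\rm far}$ be the velocity induced by the region $|y|>2R$. By symmetry, $u_{\rm far}(0)=0$ and $\nabla u_{\rm far}(0)=\sigma(t,2R)D$. Hence \eqref{mass} gives
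\begin{equation}\label{far}
 |\nabla u_{\rm far}-\sigma D|\le CA\Lambda\quad\text{in }B_{3R/2}.
\end{equation}

(a) The ball $|y|<R/2$ contributes at most $CA\Lambda R$ to $u(x)$, by \eqref{mass}. It remains to treat $R/2\le|y|\le2R$. Let $d$ be the distance from $(r,z)$ to $(r',z')$. Then
\[
 \int_0^{2\pi}\frac{d\vartheta}{|x-y|^2}=\frac{2\pi}{d\sqrt{d^2+4rr'}}\le\frac{2\pi}{d\,r'} ,
\]
so this region contributes at most $C\iint|\omega|\,d^{-1}dr'dz'$. Use (K2) where $r'\le8|z'|$. Elsewhere $r'\ge R/3$, and we use (K3). Together these give $\iint|\omega|^{5/2}dr'dz'\le C(A\Lambda)^{5/2}R^2$. Since $d^{-5/3}$ is locally integrable in the plane, H\"older's inequality bounds the contribution by $CA\Lambda R$.

(b) The far field is covered by \eqref{far}. Let $B=B(x,R/50)$. On $B_{2R}\setminus B$, the Biot--Savart kernels at $x$ and $x'$ differ by at most $ChR^{-3}$, so this set contributes at most $CA\Lambda h$. The ball $B$ lies in the cone $r\le8z$, where (K2) gives
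\[
 |\omega(y)|\le CA\Lambda\bigl((r+|y-x|)/R\bigr)^{1/4}.
\]
The set $|y-x|\le2h$ contributes at most $CA\Lambda h$. The rest of $B$ contributes at most
\[
 CA\Lambda h\int_h^R\Bigl(\frac{r+s}R\Bigr)^{1/4}\frac{ds}s
 \le CA\Lambda h\Bigl(1+\Bigl(\frac rR\Bigr)^{1/4}\log_+\frac rh\Bigr).
\]

(c) Both cutoffs in \eqref{obstacle} equal one for $16R\le|y|\le R_0$. Since $q\ge Q_N\ge0$ for $z>0$,
\[
 \sigma\ge c\int_{16R}^{R_0}\Lambda(s)\frac{ds}s=\frac c2\bigl(\Lambda(16R)^2-\Lambda_0^2\bigr).
\]
As $\Lambda\ge2\Lambda_0-2$, this is at least $c_0\Lambda^2$ for an absolute $c_0>0$.
\end{proof}

Call $\mathcal H=\{\rho_N(t)/8\le|x|\le4R_1\}$ the \emph{hyperbolic region}. There is an absolute $C$ such that, with
\[
 \delta=\frac{CA}{\Lambda(|x|)},
\]
the factor $CA\Lambda$ in Lemma~\ref{velocity}(b) is at most $\delta\sigma$ in $\mathcal H$, and
\begin{equation}\label{rates}
 \Bigl|\frac{u^r}r-\sigma\Bigr|\le\delta\sigma\ \text{ in }\mathcal H,\qquad
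 \Bigl|\frac{u^z}z+2\sigma\Bigr|\le\delta\sigma\ \text{ in }\mathcal H\cap\{r\le8z\}.
\end{equation}
These follow from (a) and (c), except for the first bound when $r<|x|/100$. In that case, apply (b) with $x'$ the projection of $x$ onto the axis. Taking $\Lambda_0$ large after $A$ makes $\delta$ as small as we wish in $\mathcal H$. In particular, we assume $\delta\le1/100$.

\subsection{Particles that meet the obstacle}

For fixed $N$ the vorticity is bounded, so $u$ is log-Lipschitz and has a unique volume-preserving flow.

\begin{lemma}\label{paths}
Let $q\in\mathcal K_N$. Let $X(t)$ be a trajectory of $U[q]$ with coordinates $r(t),z(t)$. Suppose $Q_N(s,X(s))>0$, and put $\ell=|X(s)|$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item If $\ell\ge R_1$, then $|X(t)-X(s)|\le\ell/100$ on $[0,T]$.
\item If $\ell<R_1$, then $\rho_N(t)/3\le|X(t)|\le2R_1$ on $[0,T]$. The function $r$ increases, and $r/z$ increases whenever $r\le8z$. Moreover,
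\[
 r\le2z\ \text{ and }\ z\ge\rho_N/3\quad\text{on }[0,s],\qquad r\ge z/2\quad\text{on }[s,T].
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Lemma~\ref{velocity}(a) gives the speed bound
\begin{equation}\label{speed}
 |u(x)|\le CA\Lambda(|x|)^2|x|\qquad(|x|\le4R_0).
\end{equation}
For $|x|\ge R_1/2$ the right side is at most $CA\Lambda_0^2|x|$. A small $c_1$ in \eqref{parameters} now gives (a), and also the bound $|X|\le2R_1$ in (b).

While the particle is in $\mathcal H$, the monotonicity statements follow from \eqref{rates}, and they give the two cone conditions. It remains to keep the particle away from the inner edge of $\mathcal H$. At time $s$, both $r$ and $z$ are at least $\ell/\sqrt5\ge\rho_N(s)/\sqrt5$. For $t\ge s$, the radius $r$ increases while $\rho_N$ does not, so $r\ge\rho_N/\sqrt5$.

For $t\le s$, suppose $\rho_N/8\le z\le\rho_N/\sqrt5$. Then $|X|\le\rho_N$, so $\sigma\ge c_0\Lambda(\rho_N)^2$. By \eqref{front} and \eqref{rates},
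\[
 \bigl(\log(z/\rho_N)\bigr)'\le-\sigma+\tfrac12c_0\Lambda(\rho_N)^2<0 .
\]
Thus $z/\rho_N$ cannot fall below $1/\sqrt5$ as time runs backward from $s$.
\end{proof}

\section{The singular evolution}\label{s4}

\subsection{The obstacle problem at a finite cutoff}

For $q\in\mathcal K_N$, let $X(s;t,x)$ be the position at time $s$ of the particle of $U[q]$ that is at $x$ at time $t$. Define
\begin{equation}\label{map}
 (\mathcal Tq)(t,x)=\max_{0\le s\le T}Q_N\bigl(s,X(s;t,x)\bigr)\qquad(z>0),
\end{equation}
and extend this function oddly. It is constant along the trajectories of $U[q]$.

\begin{proposition}\label{fixed}
For a suitable absolute constant $A$ and all large $\Lambda_0$, the map $\mathcal T$ has a fixed point $q_N\in\mathcal K_N$ for every $N$.
\end{proposition}

\begin{proof}
Put $\tilde q=\mathcal Tq$. We first show that $\tilde q\in\mathcal K_N$. Taking $s=t$ in \eqref{map} gives $\tilde q\ge Q_N$, and Lemma~\ref{paths} gives the rest of (K1). At a point where $\tilde q(t,x)>0$, choose a maximizing time $s$ and put $\ell=|X(s;t,x)|$. Then
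\begin{equation}\label{value}
 \tilde q(t,x)\le\Lambda(\ell)/\ell .
\end{equation}

\emph{The pointwise bound.} We claim that, with $C$ independent of $A$,
\begin{equation}\label{improved}
 r\tilde q\le C\Lambda(|x|)(r/z)^{1/4}\qquad(r\le8z).
\end{equation}
If $\ell\ge R_1$, then $r\asymp z\asymp\ell$ by Lemma~\ref{paths}(a), and \eqref{value} suffices. The same holds if $\ell<R_1$ and $t\ge s$. Indeed, on $[s,t]$ the particle then stays in the cone $r\le8z$, with $r$ increasing and $z$ decreasing, and $r/z$ grows by a factor of at most $16$.

Now let $\ell<R_1$ and $t<s$, and put $a=\log(r(s)/r(t))\ge0$. By \eqref{rates}, $z(s)\le z(t)\le z(s)e^{5a/2}$. Hence $r/z\ge ce^{-7a/2}$ at time $t$, and $\Lambda(\ell)\le C(1+a)\Lambda(|x|)$ by \eqref{slow}. Therefore
\[
 r\tilde q\le e^{-a}\Lambda(\ell)\le C(1+a)e^{-a}\Lambda(|x|)\le C\Lambda(|x|)(r/z)^{1/4}.
\]
This proves \eqref{improved}, and hence (K2) for large $A$.

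\emph{The integral bound.} Fix $t$ and the shell $R/2\le|x|\le R$. By \eqref{improved}, its part inside the cone contributes at most $C\Lambda(R)^{5/2}R^3$ to (K3).

Consider a point of the shell with $r>8z$ and $\tilde q>0$. By Lemma~\ref{paths}, it has $\ell<R_1$ and $s<t$. On $[s,t]$ its trajectory satisfies $|X|\le\sqrt5\,r\le3R$. Put $\ell_j=3R\,2^{-j}$, and let $Z_j$ be the set of such points with $\ell_j/2<\ell\le\ell_j$. On $Z_j$,
\[
 r\tilde q\le C(1+j)2^j\Lambda(R),\qquad t-s\le C(1+j)\Lambda(R)^{-2}.
\]
The first bound is \eqref{value}. The second holds because $(\log r)'\ge c\Lambda(R)^2$ on $[s,t]$ and $r(t)/r(s)\le C2^j$.

By \eqref{speed}, a particle in $B_{\ell_j}$ remains in $B_{2\ell_j}$ for a time $\tau_j=c/(A\Lambda(\ell_j)^2)$. Every particle of $Z_j$ was thus in $B_{2\ell_j}$ at one of the times $t-k\tau_j$, where $k$ is an integer with $0\le k\le CA(1+j)^3$. The flow preserves volume, so
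\[
 |Z_j|\le CA(1+j)^3\,2^{-3j}R^3 .
\]
The integral in (K3) is therefore at most
\[
 CA\,\Lambda(R)^{5/2}R^3\sum_{j\ge0}(1+j)^{11/2}2^{-j/2}\le CA\,\Lambda(R)^{5/2}R^3 .
\]
This proves (K3) once $A^{3/2}\ge C$. We now fix $A$.

\emph{The fixed point.} For fixed $N$, the fields $U[q]$ with $q\in\mathcal K_N$ are uniformly bounded and share a log-Lipschitz modulus. Their flows are therefore uniformly H\"older continuous, and they depend continuously on $q$ in the uniform norm. Since $Q_N$ is Lipschitz, $\mathcal T$ is continuous and has relatively compact image. Schauder's theorem applies.
\end{proof}

The fixed point is transported by its own velocity. Hence $u_N=U[q_N]$ solves \eqref{euler}.

\subsection{The modulus of the initial vorticity}

\begin{proposition}\label{holder}
There is an absolute constant $\kappa$ such that, for $\Lambda_0$ large and fixed, the vorticities $\curl u_N(0)$ satisfy \eqref{modulus} uniformly in $N$.
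\end{proposition}

\begin{proof}
Write $q_0=q_N(0)$. By Lemma~\ref{paths}, in the upper half-space $q_0$ is supported where $r\le3z$ and $|x|\ge\rho(0)/3$. So its support stays away from the plane $z=0$, uniformly in $N$. We claim that for $x,x'$ in the upper half-space, with $0<r=r(x)\le4R_0$ and $h=|x-x'|$,
\begin{equation}\label{onesided}
 q_0(x)\le C_*r^{-2/3}\Lambda(r)^{\kappa},\qquad
 q_0(x)-q_0(x')\le C_*r^{-2/3}\Lambda(r)^{\kappa}(h/r)^{1/2}.
\end{equation}

We may assume $q_0(x)>0$. Let $s$ be a maximizing time for $x$ in \eqref{map}, and let $\ell$ be as before. Let $h(t)$ be the distance between the trajectories from $x$ and $x'$. The obstacle is nonnegative and its gradient is at most $C\Lambda(|y|)|y|^{-2}$. So \eqref{map} gives
\begin{equation}\label{compare}
 q_0(x)\le\frac{\Lambda(\ell)}\ell,\qquad q_0(x)-q_0(x')\le C\frac{\Lambda(\ell)}{\ell^2}\,h(s).
\end{equation}

Suppose first that $\ell\ge R_1$. Then $r\ge R_1/3$, and the trajectory from $x$ stays in the cone $r\le3z$. While $h(t)$ is small, Lemma~\ref{velocity} gives
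\[
 h'\le CA\Lambda_0^2\,h+CA\Lambda_0\,h\log(1/h).
\]
Since $A\Lambda_0T$ is small, $h(s)\le C_*h(0)^{1/2}$ for small $h(0)$. This proves \eqref{onesided} in this case.

Now suppose $\ell<R_1$. On $[0,s]$ the trajectory from $x$ lies in $\mathcal H\cap\{r\le2z\}$. Along it, \eqref{rates} gives $\Lambda(z)'\ge\sigma$ and $(\log(r/z))'\ge\sigma$. Also $\delta\le CA/\Lambda(z)$. It follows that
\begin{equation}\label{errors}
 m:=\int_0^s\delta\sigma\,dt\le CA\log\Lambda(\ell),\qquad
 \int_0^s\delta\sigma\Bigl(\frac rz\Bigr)^{1/4}dt\le C\sup\delta\le\log2 .
\end{equation}
Again by \eqref{rates}, $|(\log(r^2z))'|\le3\delta\sigma$. Since $z(0)\ge\rho(0)/3$, we obtain
\begin{equation}\label{scale}
 \ell^{-1}\le C_*\,r(0)^{-2/3}e^{m}.
\end{equation}

Put $y(t)=\log(r(t)/h(t))$. The largest eigenvalue of $D$ is $1$. Thus, while $y\ge\log100$, Lemma~\ref{velocity}(b) and \eqref{rates} give
\[
 y'\ge-2\delta\sigma-\delta\sigma(r/z)^{1/4}y .
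\]
If $y(0)\ge4m+10$, then \eqref{errors} and a continuity argument give $y\ge\frac12(y(0)-4m)\ge5$ on $[0,s]$. Hence $h(s)\le\ell e^{2m}(h(0)/r(0))^{1/2}$, and \eqref{compare} yields
\[
 q_0(x)-q_0(x')\le C\,\frac{\Lambda(\ell)}\ell\,e^{2m}\Bigl(\frac{h(0)}{r(0)}\Bigr)^{1/2}.
\]
If $y(0)<4m+10$, the same inequality follows from the first bound in \eqref{compare} and $q_0(x')\ge0$. Now insert \eqref{errors} and \eqref{scale}. Since $r(0)\le\ell$, we have $\Lambda(\ell)\le\Lambda(r(0))$. This proves \eqref{onesided} with $\kappa=1+CA$.

Finally let $\omega_0=-q_0x^\perp$, so that $|\omega_0|\le C_*r^{1/3}\Lambda(r)^\kappa$. If $h\ge r/2$, both points lie within $3h$ of the axis, and this bound gives \eqref{modulus}. If $h<r/2$, their radii are comparable. Applying \eqref{onesided} in both orders gives
\[
 |\omega_0(x)-\omega_0(x')|\le C_*r^{1/3}\Lambda(r)^\kappa(h/r)^{1/2}\le C_*h^{1/3}\Lambda(h)^\kappa .\qedhere
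\]
\end{proof}

\subsection{Removing the cutoff}

From now on $\Lambda_0$ is fixed. Choose a radial, nonincreasing $\phi\in C_c^\infty(B_1)$ that is constant on $B_{1/2}$ and has integral one. Put
\begin{equation}\label{J}
 \phi_n(x)=e^{3n}\phi(e^nx),\qquad J_n(v)=\int_{\R^3}\partial_z\phi_n\;v^z\,dx .
\end{equation}
Thus $J_n(v)$ is the mean rate of axial compression at scale $e^{-n}$, and
\begin{equation}\label{Jbound}
 |J_n(v)|\le Ce^{5n/2}\norm v_2 .
\end{equation}

\begin{proposition}\label{limit}
There is an energy-conserving solution $u\in C([0,T];L^2)\cap L^\infty_t(H^1\cap L^\infty)$ with $u(0)\in\mathscr A_\kappa$ and the following properties.
\begin{enumerate}[label=\textup{(\alph*)}]
\item At every time, $u(t)\in\mathcal X$ and $\nabla u(t)\in L^1$.
\item The solution is classical on $[0,T_*)$. Its vorticity is unbounded at every $t\in[T_*,T]$.
\item For all large $n$ and all $t\in[T_*,T]$, we have $J_n(u(t))\ge c_0n^2$.
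\end{enumerate}
\end{proposition}

\begin{proof}
By (K1) and (K3), the vorticities of the $u_N$ have a common compact support and are bounded in $L^\infty_tL^{5/2}$. Together with \eqref{speed}, this bounds $u_N$ in $L^\infty_t(H^1\cap L^\infty)$, with uniform decay $O(|x|^{-2})$ at infinity. Hence $\partial_tu_N=-\PP(u_N\cdot\nabla u_N)$ is bounded in $L^\infty_tL^2$. A subsequence converges in $C_tL^2$ to a solution $u$. This regularity justifies the energy identity for $u$. Proposition~\ref{holder} gives $u(0)\in\mathscr A_\kappa$.

(a) By \eqref{onesided} and transport, $q_N(t)$ is bounded in $L^2$. So $u(t)\in\mathcal X$. The vorticity has compact support and mean zero, so $\nabla u=O(|x|^{-4})$ at infinity and $\nabla u(t)\in L^1$.

(b) Let $t\le t_1<T_*$. In the cone $r\le8z$, conditions (K1) and (K2) bound the vorticity by $CA\Lambda(\rho(t_1))$. Outside the cone, the maximum in \eqref{map} is attained before time $t$, so $q_N\le\Lambda(\rho(t_1))/\rho(t_1)$. Thus $\curl u$ is bounded on $[0,t_1]$. By (F1) and (F2), $u$ is classical on $[0,T_*)$.

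For $t\ge T_*$ we have $\rho_N(t)\to0$. The inequality $q_N\ge Q_N$ passes to the weak limit and gives
\[
 |\curl u(t,x)|\ge\frac r{|x|}\,\psi\Bigl(\frac rz\Bigr)\log\frac1{|x|}
 \qquad\text{for almost every }x\in B_{R_0}\text{ with }z>0 .
\]

(c) The function $-2z\,\partial_z\phi_n$ is nonnegative and has integral $2$. It is supported where $n\le\Lambda(|x|)\le n+1$. For $t\ge T_*$ and $N$ large, Lemma~\ref{velocity}(a) and (c) give $J_n(u_N(t))\ge2c_0n^2-CAn$. Let $N\to\infty$, and then take $n$ large.
\end{proof}

\section{Transfer of an energy deficit between scales}\label{s5}

Fix $t_0\in[T_*,T)$ and put $E=\norm{u(0)}_2^2$.

\begin{definition}
A \emph{relaxed solution} on $[t_0,T]$ is a pair $(w,M)$. Here $w$ is divergence free and weakly continuous in $L^2$, the symmetric matrix field $M$ lies in $L^\infty_tL^1_x$, and
\begin{equation}\label{relaxed}
 w(t)=u(t_0)-\PP\Div\int_{t_0}^tM(s)\,ds,\qquad M\ge w\otimes w .
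\end{equation}
Its \emph{energy} at time $t$ is $\int\tr M(t)\,dx$.
\end{definition}

The pair $(u,u\otimes u)$ is a relaxed solution of energy $E$. By Jensen's inequality, relaxed solutions form a convex set. The energy is an affine function on this set.

\subsection{One scale}

For large $n$, define
\begin{equation}\label{clocks}
 \lambda_n=\tfrac12c_0n^2,\qquad \beta_n=e^{-5n},\qquad \epsilon_n=\tfrac12\beta_{n+1},\qquad
 t_n=t_0+\sum_{k\ge n}\frac{\log(1+4e^5)}{2\lambda_k}.
\end{equation}
These times decrease to $t_0$, and $t_n-t_0\le C/n$. Choose $n_0$ so large that $t_{n_0}<T$ and that, for $n\ge n_0$, Proposition~\ref{limit}(c) holds and
\begin{equation}\label{detect}
 |J_n(f)|\ge\lambda_n\quad\Longrightarrow\quad\norm f_2^2\ge4\beta_n .
\end{equation}
The last condition can be met because of \eqref{Jbound}.

\begin{lemma}\label{step}
For each $n\ge n_0$ there is a relaxed solution $(w_n,M_n)$ whose energy is $E$ before $t_{n+1}$, at most $E+\epsilon_n/2$ on $(t_{n+1},t_n)$, and at most $E-\beta_n$ after $t_n$.
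\end{lemma}

\begin{proof}
Let $b(t)=\epsilon_ne^{2\lambda_n(t-t_{n+1})}$. By \eqref{clocks}, $b(t_n)=\epsilon_n+2\beta_n$. Apply Lemma~\ref{forced} on $[t_{n+1},t_n]$, with datum $u(t_{n+1})$ and stress $b\,\phi_n\,e_z\otimes e_z$. Call the resulting field $v$.

The function $J_n(v(t))$ is continuous and is at least $2\lambda_n$ at time $t_{n+1}$. Let $\tau$ be the first time at which it equals $\lambda_n$, with $\tau=t_n$ if there is no such time. On $[t_{n+1},\tau]$, inequality \eqref{forcedenergy} gives
\begin{equation}\label{extract}
 \norm{v(t)}_2^2\le E-2\lambda_n\int_{t_{n+1}}^tb=E-\bigl(b(t)-\epsilon_n\bigr).
\end{equation}

Before $t_{n+1}$, take $(w_n,M_n)=(u,u\otimes u)$. On $[t_{n+1},\tau]$, take
\[
 w_n=\tfrac12(u+v),\qquad M_n=\tfrac12\bigl(u\otimes u+v\otimes v+b\,\phi_n\,e_z\otimes e_z\bigr).
\]
By \eqref{extract}, the energy on this interval is at most $E+\epsilon_n/2$. At time $\tau$, the parallelogram law and \eqref{extract} give
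\[
 \norm{w_n(\tau)}_2^2\le E-\tfrac12\bigl(b(\tau)-\epsilon_n\bigr)-\tfrac14\norm{u(\tau)-v(\tau)}_2^2 .
\]
Both subtracted terms are nonnegative. If $\tau=t_n$, the first equals $\beta_n$. Otherwise $J_n(u(\tau)-v(\tau))\ge\lambda_n$, and the second is at least $\beta_n$ by \eqref{detect}. In either case $\norm{w_n(\tau)}_2^2\le E-\beta_n$.

Since $w_n(\tau)\in\mathcal X$, we may continue $w_n$ on $[\tau,T]$ by Lemma~\ref{forced} with $b=0$, and set $M_n=w_n\otimes w_n$ there.
\end{proof}

\subsection{All scales}

\begin{proposition}\label{deficit}
There are a relaxed solution $(w,M)$ and a constant $C_1$ such that, for almost every $t\in(t_0,T)$,
\[
 \int_{\R^3}\tr M(t)\,dx\le E-d(t),\qquad d(t)=\exp\Bigl(-\frac{C_1}{t-t_0}\Bigr).
\]
\end{proposition}

\begin{proof}
Take $(w,M)=\sum_{n\ge n_0}\theta_n(w_n,M_n)$ with $\theta_n=2^{n_0-n-1}$. The weights sum to one and the terms are uniformly bounded, so this is a relaxed solution.

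Let $t\in(t_{n+1},t_n)$. The terms with index below $n$ have energy $E$, and those with index above $n$ have energy less than $E$. Keeping only the indices $n$ and $n+1$, we obtain
\[
 \int\tr M(t)\,dx-E\le\tfrac12\theta_n\epsilon_n-\theta_{n+1}\beta_{n+1}
 =-\tfrac14\theta_n\beta_{n+1}\le-ce^{-6n}.
\]
On this interval $n\le C/(t-t_0)$. After $t_{n_0}$, the energy is at most $E-\theta_{n_0}\beta_{n_0}$. The claim follows for a large $C_1$.
\end{proof}

\section{The admissible continuations}\label{s6}

\subsection{A smooth subsolution}

\begin{lemma}\label{smooth}
There are smooth fields $\tilde w,\tilde M,\tilde p$ and a continuous function $\pi_0\ge0$ on $(t_0,T)\times\R^3$, with $\tilde M$ symmetric, such that
\begin{equation}\label{linear}
 \partial_t\tilde w+\Div\tilde M+\nabla\tilde p=0,\qquad\Div\tilde w=0,
\end{equation}
and $\tilde w\otimes\tilde w\le\tilde M+\pi_0I$. Moreover, $\tilde w(t)\rightharpoonup u(t_0)$ in $L^2$ as $t\downarrow t_0$. The function
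\[
 \tilde e(t)=\int_{\R^3}(\tr\tilde M+3\pi_0)\,dx
\]
is continuous and satisfies $\tilde e<E-d/2$.
\end{lemma}

\begin{proof}
Let $(w,M)$ be given by Proposition~\ref{deficit}. Write $w_0=u(t_0)$ and $F(t)=\int_{t_0}^tM$. Let $(\chi_j)_{j\ge1}$ be a locally finite smooth partition of unity on $(t_0,T)$ whose members have compact support. Let $\mathcal J_j$ be the composition of $e^{\eta_j\Delta}$ with a nonnegative time mollifier of width $\eta_j$. The small numbers $\eta_j\to0$ are chosen below.

On $\supp\chi_j$, the pair $(\mathcal J_jw,\mathcal J_jM)$ is smooth and solves $\partial_t\mathcal J_jw+\PP\Div\mathcal J_jM=0$. Jensen's inequality gives $\mathcal J_jM\ge\mathcal J_jw\otimes\mathcal J_jw$. For small $\eta_j$, we also have $\int\tr\mathcal J_jM\le E-\frac34d$ there.

Since $\Delta w_0=\Div(\nabla w_0+\nabla w_0^{\mathsf T})$, equation \eqref{relaxed} gives
\begin{equation}\label{potential}
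 \mathcal J_jw=e^{\Delta}w_0-\PP\Div G_j,\qquad
 G_j=\mathcal J_jF+\int_{\eta_j}^1e^{s\Delta}(\nabla w_0+\nabla w_0^{\mathsf T})\,ds .
\end{equation}
The function $F$ is continuous with values in $L^1$, and $\nabla w_0\in L^1$ by Proposition~\ref{limit}(a). So, as $\eta_j\to0$, the field $G_j$ converges in $L^1$, uniformly on $\supp\chi_j$, to a limit $G_\infty$ whose formula does not involve $j$. Choose $\eta_j$ so that
\[
 \norm{\chi_j'(t)\,(G_j-G_\infty)(t)}_{L^1}\le2^{-j}d(t)/100\qquad\text{for all }t,
\]
where matrices are measured in the operator norm.

Put $G=\sum_j\chi_j'G_j$. This field is smooth. Since $\sum_j\chi_j'=0$, it satisfies $\norm{G(t)}_{L^1}\le d(t)/100$. Define
\[
 \tilde w=\sum_j\chi_j\,\mathcal J_jw,\qquad \tilde M=\sum_j\chi_j\,\mathcal J_jM+G,\qquad\pi_0=|G| .
\]
By \eqref{potential}, $\sum_j\chi_j'\mathcal J_jw=-\PP\Div G$. Hence $\partial_t\tilde w+\PP\Div\tilde M=0$, which is \eqref{linear} with a smooth pressure. The matrix inequality follows from convexity and $G+|G|I\ge0$. Also
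\[
 \tilde e\le E-\tfrac34d+6\norm G_{L^1}<E-\tfrac12d ,
\]
and $\tilde e$ is continuous because $\tilde M$ and $G$ are continuous with values in $L^1$. The weak continuity of $w$ gives the initial trace.
\end{proof}

\subsection{Convex integration and the main theorem}

We use the subsolution criterion of De Lellis and Sz\'ekelyhidi; see \cite{DS10} and \cite[Theorem 2.4]{DS12}. It is stated there in terms of the trace-free part of $\tilde M$ and the energy density $\frac12(\tr\tilde M+3\pi_1)$.

\begin{theorem}[De Lellis--Sz\'ekelyhidi]\label{DLS}
Let $(\tilde w,\tilde M,\tilde p)$ be a smooth solution of \eqref{linear} on $(t_0,T)\times\R^3$, with $\tilde M$ symmetric. Suppose that $\tilde w(t)\rightharpoonup w_0$ in $L^2_{\rm loc}$ as $t\downarrow t_0$. Let $\pi_1$ be a continuous function with $\tilde w\otimes\tilde w<\tilde M+\pi_1I$ everywhere. Then there is a weak solution $v$ of \eqref{euler} on $(t_0,T)\times\R^3$, with datum $w_0$ at time $t_0$, such that $|v|^2=\tr\tilde M+3\pi_1$ almost everywhere.
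\end{theorem}

\begin{proof}[Proof of Theorem~\ref{main}]
Part (i) follows from Proposition~\ref{unique} and (F2).

For part (ii), take $u$ from Proposition~\ref{limit} and fix $t_0\in[T_*,T)$. Let $e$ be continuous with $E-d/2\le e\le E$. For $\xi\in\R^3$, let $g_\xi$ be the standard Gaussian probability density centered at $\xi$. With the fields of Lemma~\ref{smooth}, set
\[
 \pi_1(t,x)=\pi_0(t,x)+\tfrac13\bigl(e(t)-\tilde e(t)\bigr)g_\xi(x).
\]
The added term is strictly positive, so Theorem~\ref{DLS} applies. It gives a weak solution $v_\xi$ with datum $u(t_0)$ and
\[
 |v_\xi|^2=\tr\tilde M+3\pi_0+(e-\tilde e)g_\xi .
\]
In particular, $\norm{v_\xi(t)}_2^2=e(t)$ for almost every $t$. A weak solution in $L^\infty_tL^2_x$ has a weakly continuous representative. Extending $v_\xi$ by $u$ on $[0,t_0]$ therefore gives an admissible solution with datum $u(0)$. Different centers $\xi$ give different energy densities at almost every time after $t_0$.

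Finally, replace each solution $v(t,x)$ by $T_*v(T_*t,x)$. This preserves the equations and the class $\mathscr A_\kappa$, and it sends the times $T_*$ and $T$ to $1$ and $2$. For a sufficiently large $C_0$, every profile satisfying \eqref{profile} is a rescaling of one of the profiles treated above. This proves part (ii).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{sharp}]
If $\alpha\ge1/3$, the data belong to $\mathscr A_0$, and part (i) applies. If $\alpha<1/3$, the vorticity of the datum in part (ii) belongs to $C_c^\alpha$.
\end{proof}

\end{document}
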